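\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,times}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{R}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\title{Ricci Flow from Riemannian Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

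\begin{document}
\maketitle

\begin{abstract}
In every dimension, we start the Ricci flow from any compact piecewise smooth Riemannian polyhedron whose cone angles are at most $2\pi$. The flow lives on an orbifold, and on a manifold if the polyhedron is a PL manifold. It inherits any distributional lower bound on the scalar curvature, and any nonnegative one on the PIC1 curvature, the curvature operator or the cosectional curvature. When the simplices have constant curvature $\kappa$, and without assuming compactness, we smooth the metric within any given neighbourhood of the codimension two skeleton, keeping the cosectional curvature above $\kappa-\ep$. This proves Petrunin's smoothing conjecture for every $\kappa$.
\end{abstract}

\section{Introduction}

A basic question about a singular space with a lower curvature bound is whether it can be approximated by smooth spaces obeying the same bound. The first examples to consider are those glued from finitely many smooth pieces. For these one can read off what the curvature bound should mean, but the singularities are nested to a depth that grows with the dimension.

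\begin{definition}
An $n$-dimensional \emph{Riemannian polyhedron} is a connected, locally finite simplicial complex $X$ with a smooth Riemannian metric on each closed $n$-simplex, such that these metrics induce the same metric on common faces. We require that every simplex lies in an $n$-simplex, that every $(n-1)$-simplex lies in exactly two, and that simplices of codimension at least two have connected links. We call $X$ \emph{$\kappa$-polyhedral} if all its $n$-simplices are geodesic simplices of constant curvature $\kappa$.
\end{definition}

We write $d_X$ for the length metric and $X^{(j)}$ for the $j$-skeleton, and we take $n\geq 3$ throughout. The curvature of $X$ has three parts. Inside the $n$-simplices there is the curvature tensor $\cR$. Along an $(n-1)$-simplex, with unit conormal $\nu$, there is the sum $B$ of the two second fundamental forms, signed so that $B\geq 0$ when both sides are convex. Along an $(n-2)$-simplex there is the \emph{cone angle}, the sum of the dihedral angles, which may vary from point to point.

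A complete $\kappa$-polyhedral space has curvature at least $\kappa$ in the sense of Alexandrov exactly when its cone angles are at most $2\pi$. Petrunin \cite{Pet03} found that the smooth counterpart of this condition is a lower bound on \emph{cosectional curvature}, which is stronger even than a lower bound on the curvature operator. We write it as $\cR\succeq\kappa\cI$ and recall it in Section \ref{cones}. He proposed the following.

\begin{conj}[\cite{Pet03}, see also \cite{LMPS}]\label{conj}
A $\kappa$-polyhedral space with cone angles at most $2\pi$ can be approximated by Riemannian orbifolds with $\cR\succeq(\kappa-\ep)\cI$, for any $\ep>0$.
\end{conj}

\noindent
Lebedeva, Matveev, Petrunin and Shevchishin \cite{LMPS} proved this for compact three-manifolds with $\kappa=0$. We understand that Bamler and Cabezas-Rivas \cite{BCR} have recently obtained the compact case with $\kappa=0$ in all dimensions, by flowing metrics that satisfy the curvature condition up to a small integral error. We have not been able to consult their text, and we claim no priority for that case or for the tools in Sections \ref{cones} and \ref{flows}.

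Less is known when the simplices are curved. Gluing along a smooth hypersurface was treated by Miao \cite{Miao} for scalar curvature, and by Schlichting \cite{Sch} for the curvature operator and related conditions. Li and Mantoulidis \cite{LM} asked which singular sets can be tolerated in the theory of nonnegative scalar curvature. They handled smooth edges in all dimensions, and skeleta in dimension three. The Ricci flow has been started from positively curved cones by Deruelle \cite{Der}, from isolated conical singularities by Gianniotis and Schulze \cite{GS}, and from conical singularities along a curve by Lavoyer \cite{Lav}. Our main result allows strata of every codimension, with normal cones that vary along the strata. For existence it assumes only the angle condition.

\begin{theorem}[\textbf{\emph{Ricci flow from Riemannian polyhedra}}]\label{main}
Let $X$ be a compact Riemannian polyhedron with cone angles at most $2\pi$. Then the topological space $X$ carries a smooth orbifold structure, which is a manifold structure if $X$ is a PL manifold, and a smooth Ricci flow $g(t)$, $t\in(0,T]$, such that $d_{g(t)}\to d_X$ uniformly as $t\downarrow0$ and, for some $C<\infty$,
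\begin{equation}\label{mainest}
|\Rm|_{g(t)}\leq \frac Ct\qquad\text{and}\qquad \cR_{g(t)}\succeq-\frac{C}{\sqrt t}\,\cI .
\end{equation}
Moreover, the following hold for $\kappa\in\R$ and $t\in(0,T]$.
\begin{enumerate}
\item[1)] If $\Sc\geq\kappa$ in the $n$-simplices and $\tr B\geq0$, then $\Sc_{g(t)}\geq\kappa$.
\item[2)] Let $\cC$ be the cone of nonnegative cosectional curvature, of nonnegative curvature operator, of nonnegative complex sectional curvature, or of weakly PIC1 curvature. Suppose that $\cR-\kappa\cI\in\cC$ in the $n$-simplices and that $B\wedge\nu^2\in\cC$ (which holds if $B\geq 0$). Then $\cR_{g(t)}-\kappa\cI\in\cC$ if $\kappa\geq0$, and $\cR_{g(t)}-C\kappa\cI\in\cC$ if $\kappa<0$.
\end{enumerate}
\end{theorem}

\noindent
For $\kappa$-polyhedral spaces we can dispense with compactness, avoid the loss of a constant when $\kappa<0$, and leave the metric untouched away from the skeleton. This settles Conjecture \ref{conj}.

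\begin{theorem}[\textbf{\emph{Local smoothing of polyhedral spaces}}]\label{local}
Let $\kappa\in\R$ and let $X$ be a $\kappa$-polyhedral space with cone angles at most $2\pi$. Given $\ep>0$ and a neighbourhood $U$ of $X^{(n-2)}$, there is a smooth Riemannian orbifold structure on $X$ that agrees with the given metric outside $U$ and satisfies
$$\cR\succeq(\kappa-\ep)\cI .$$
It is a manifold structure if $X$ is a PL manifold. If $X$ is complete, then these metrics can be chosen complete and converging to $X$ in the pointed Gromov--Hausdorff sense as $\ep\downarrow0$.
\end{theorem}

\noindent
In particular, a complete PL manifold of this type is a noncollapsed $\mathrm{IC}_1$-limit space, so it admits a pyramid Ricci flow by \cite[Theorem 1.5]{MT}.

Theorem \ref{main} has two consequences that do not mention the flow. The second follows from the strong maximum principle for the scalar curvature, and answers the question of Li and Mantoulidis for piecewise smooth metrics in all dimensions, up to the choice of smooth structure.

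\begin{corollary}
Let $X$ be a closed PL manifold, made into a Riemannian polyhedron with cone angles at most $2\pi$. Then $X$ is homeomorphic to a smooth manifold. If also $\Sc\geq0$ and $\tr B\geq0$, then $X$ is either homeomorphic to a smooth manifold of positive scalar curvature, or isometric to a smooth Ricci-flat manifold.
\end{corollary}

\noindent
For instance, every piecewise smooth metric on Kervaire's manifold \cite{Ker} has a cone angle exceeding $2\pi$ somewhere.

\begin{remark}
For curved simplices we do not obtain the sharp constant in part 2) of Theorem \ref{main} when $\kappa<0$. Nor do we address lower bounds on sectional or Ricci curvature alone when $n\geq4$, since the flow does not preserve them.
\end{remark}

The proofs are built on the idea behind the Pyramid Extension Lemma of McLeod and Topping \cite[Lemma 4.1]{MT}. In the presence of a lower curvature bound, the constant in the estimate $|\Rm|\leq C/t$ depends only on volume ratios. One can therefore restart a flow any number of times without this constant deteriorating. In \cite{MT} the restarts prolong a flow in time. In our \emph{Cone Extension Lemma} \ref{CEL} they carry a smoothing of one cone over to a neighbouring cone, and iterating it we smooth every cone whose link satisfies $\cR\succeq\cI$. In Section \ref{euclid} we insert these smoothings along the simplices of a Euclidean polyhedron, one codimension at a time. The size of the insertion is a concave function on the simplex, which gives the large curvature terms a favourable sign. This step is related to the bending of edges in \cite{LMPS}, and Ontaneda \cite{Ont} uses an induction over links in negative curvature. In Section \ref{curved} we reduce curved simplices to Euclidean ones by subdivision, and the flow removes the resulting error.

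\section{A brief review of cosectional curvature}\label{cones}

For symmetric bilinear forms $A$ and $B$, let $A\wedge B$ be the algebraic curvature tensor whose value on the pair $(u\wedge v,u\wedge v)$ is
$$\tfrac12\big(A(u,u)B(v,v)+A(v,v)B(u,u)\big)-A(u,v)B(u,v).$$
Thus $\cI=g\wedge g$ has sectional curvature one. Let $\cC_{\cos}$ be the closed convex cone generated by the squares $\omega^2$ of simple two-forms, and write $\cR\succeq\cR'$ if $\cR-\cR'\in\cC_{\cos}$. This cone is defined without reference to a metric and is preserved by linear pull-backs. It contains $A\wedge B$ whenever $A,B\geq0$. Its dual is the cone of nonnegative sectional curvature, so $\cI$ lies in its interior and every $\cR$ satisfies $\cR\succeq-C(n)|\cR|\cI$. It is contained in the other three cones of Theorem \ref{main}, and all four imply $\Ric\geq0$.

Given one of these cones $\cC$, define pointwise
$$\lambda_\cC:=\inf\{a\in\R:\cR+a\cI\in\cC\},\qquad \ell:=(\lambda_{\cC_{\cos}})_+ .$$
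Then $\lambda_\cC\leq\ell$, and the sectional curvatures are at least $-\ell$.

\begin{lemma}\label{subsol}
There is $c_n\geq n(n-1)$ such that along any Ricci flow the functions $u=(\lambda_\cC+\kappa)_+$, for $\kappa\geq0$, and $u=(\kappa-\Sc)_+$, for $\kappa\in\R$, satisfy
\begin{equation}\label{ineq}
(\partial_t-\Delta)u\leq(\Sc+c_n\ell)\,u
\end{equation}
in the barrier sense.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{subsol}]
We have $\Sc+c_n\ell\geq0$ and $(\partial_t-\Delta)\Sc\geq 0$. It therefore suffices to prove $(\partial_t-\Delta)\lambda\leq(\Sc+c_n\ell)\lambda_+$ for $\lambda=\lambda_\cC$.

In an evolving orthonormal frame, $(\partial_t-\Delta)\cR=2Q(\cR,\cR)$, where $Q(\cR,\cR)=\cR^2+\cR^\#$ and $Q(\cR,\cI)=\Ric\wedge g$; see \cite{BW}. At a given point set $\tilde\cR=\cR+\lambda\cI$, and choose $\cS$ in the dual cone with $\langle\cS,\cI\rangle=1$ and $\langle\cS,\tilde\cR\rangle=0$. Extending $\cS$ by parallel transport and using $-\langle \cS,\cR\rangle$ as a barrier gives
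\begin{equation}\label{barrier}
(\partial_t-\Delta)\lambda\leq-2\langle\cS,Q(\tilde\cR,\tilde\cR)\rangle+4\lambda\langle\cS,\Ric(\tilde\cR)\wedge g\rangle-2(n-1)\lambda^2 .
\end{equation}
The three larger cones are invariant under Hamilton's ODE, so for them the right-hand side is nonpositive where $\lambda\leq0$. Where $\lambda>0$, the inequality $(\partial_t-\Delta)\lambda\leq\Sc\lambda+C(n)\lambda^2$ is \cite[Proposition 2.2]{BCRW}.

Now let $\cC=\cC_{\cos}$. Then $\cS$ has nonnegative sectional curvature, and $\tilde\cR=\sum\omega_i^2$ with $\omega_i$ simple and $\cS(\omega_i,\omega_i)=0$. Any pair $\omega_i,\omega_j$ lies in $\Lambda^2E$ for a subspace $E$ of dimension at most four. By Thorpe's theorem \cite{Tho}, adding a four-form to $\cS|_{\Lambda^2E}$ produces a positive semidefinite $\cS'$, which must have $\omega_i$ and $\omega_j$ in its kernel. The tensor
$$Q(\omega_i^2,\omega_j^2)=\langle\omega_i,\omega_j\rangle\,\omega_i\omega_j+\tfrac12[\omega_i,\omega_j]^2$$
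satisfies the Bianchi identity, so its pairing with $\cS$ is $\frac12\cS'([\omega_i,\omega_j],[\omega_i,\omega_j])\geq0$. Hence the first term on the right of \eqref{barrier} is nonpositive. Next, suppose that $\omega=e_1\wedge e_2$ and $\cS(\omega,\omega)=0$. In terms of the sectional curvatures $\cS_{ij}$, whose sum over $i<j$ is one,
$$0\leq\langle\cS,\Ric(\omega^2)\wedge g\rangle=\tfrac12\sum_{j\geq3}(\cS_{1j}+\cS_{2j})\leq\tfrac12=\tfrac14\Sc(\omega^2).$$
So the right-hand side of \eqref{barrier} is at most $\lambda_+\Sc(\tilde\cR)=\lambda_+(\Sc+n(n-1)\lambda)$.
\end{proof}

\section{Orbifold Flows and Curvature Estimates}\label{flows}

The next result is a variant, for orbifolds and for the cone $\cC_{\cos}$, of the estimates of Bamler, Cabezas-Rivas and Wilking \cite{BCRW} and of their extension to Kato-type bounds by M.-C. Lee \cite{Lee}. The standard facts about orbifolds that we use are listed in the appendix. All our orbifolds are connected.

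\begin{proposition}\label{exist}
Given $n\geq 3$ and $v\in(0,1]$, there exist $\ep_0>0$ and $C_0<\infty$ with the following property. Let $(M,g_0)$ be a closed Riemannian $n$-orbifold and let $r_0>0$. Suppose that
\begin{equation}\label{ahlfors}
vr^n\leq\Vol\B_{g_0}(x,r)\leq v^{-1}r^n\qquad\text{for all }x\in M,\ r\leq r_0,
\end{equation}
and that
\begin{equation}\label{dini}
\int_0^{r_0}m(r)\frac{dr}r\leq\ep_0,\qquad\text{where}\quad m(r):=\sup_{x\in M}r^{2-n}\int_{\B_{g_0}(x,r)}\ell_{g_0}.
\end{equation}
Then the Ricci flow from $g_0$ exists for $t\leq\ep_0r_0^2$ and satisfies
\begin{equation}\label{existconc}
|\Rm|_{g(t)}\leq\frac{C_0}t,\qquad\Vol\B_{g(t)}(x,\sqrt t)\geq\frac{t^{n/2}}{C_0},\qquad\ell_{g(t)}\leq C_0\frac{m(\sqrt t)}t .
\end{equation}
Moreover, every Lipschitz $u\geq0$ obeying \eqref{ineq} satisfies
\begin{equation}\label{linear}
\sup_Mu(\cdot,t)\leq C_0\,t^{-n/2}\sup_{y\in M}\int_{\B_{g_0}(y,\sqrt t)}u(\cdot,0).
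\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{exist}]
Write $d_t=d_{g(t)}$. In Steps 1 to 3 we consider an interval $[0,T]$ on which the flow exists and
\begin{equation}\label{boot}
T\leq\ep r_0^2,\qquad t\sup_M\ell(\cdot,t)\leq\ep,\qquad\int_0^T\sup_M\ell\,dt\leq\ep,
\end{equation}
where $\ep=\ep(n,v)>0$ is to be determined.

\emph{Step 1. There is $v_1=v_1(n,v)>0$ such that if $|\Rm|\leq A/s$ for $s\in(0,t]$, and $\ep\leq\ep(n,v,A)$, then $\Vol\B_{g(t)}(x,r)\geq v_1r^n$ for all $x$ and all $r\leq\sqrt t$.}

The point is that $v_1$ is independent of $A$. Consider a sequence of such flows with $\ep_i\to0$, scaled so that $t=1$, together with points $x_i$. Put $r_i=\ep_i^{-1/4}$, and note that $r_0\geq r_i^2$. By Lemma \ref{dist},
$$d_0-C(n)\sqrt A\leq d_1\leq e^{(n-1)\ep_i}d_0 .$$
So along a subsequence the metrics $d_0/r_i$ and $d_1/r_i$, based at $x_i$, have the same pointed Gromov--Hausdorff limit. This limit carries a measure satisfying \eqref{ahlfors} at all scales, so its ball of radius $\frac12$ has $n$-dimensional Hausdorff measure at least $c(n)v^2$. The metrics $d_1/r_i$ have curvature at least $-\ep_i^{1/2}$. Volume is continuous for Alexandrov spaces \cite[Theorem 10.8]{BGP}, so $\Vol\B_{g(1)}(x_i,r_i)\geq\frac12c(n)v^2r_i^n$ for large $i$. Bishop--Gromov now gives the claim with $v_1=\frac14c(n)v^2$.

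\emph{Step 2. The first two estimates of \eqref{existconc} hold on $(0,T]$.}

We claim that there is $A_0=A_0(n,v_1)$ with the following property. If a closed orbifold flow on $[\frac12,1]$ has $\ell\leq1$, and its balls of radius $r\leq\frac12$ have volume at least $v_1r^n$, then $|\Rm|\leq A_0$ at time $1$. If not, we rescale a sequence of counterexamples at points maximising $(t-\frac12)|\Rm|$. In the limit we obtain a nonflat complete ancient flow with bounded nonnegative curvature operator and Euclidean volume growth, contradicting Lemma \ref{ancient}.

Choose $\ep$ as in Step 1 for $A=2A_0$. If $|\Rm|\leq2A_0/s$ on $(0,t]$, then Step 1 and the claim give $|\Rm|\leq A_0/t$ at time $t$. By continuity this bound holds on all of $(0,T]$.

\emph{Step 3. Estimate \eqref{linear} holds on $(0,T]$.}

Constants in this step depend only on $n$ and $v$. After multiplying $u$ by $\exp(-c_n\int_0^t\sup\ell)$, we may assume that $(\partial_t-\Delta)u\leq\Sc u$. This inequality then also holds weakly. Fix $(x,t)$ and put $t_j=2^{-j}t$. Mollifying $d_{t_j}(x,\cdot)$ at a scale comparable to $\sqrt{t_j}$, and using Step 2 and Shi's estimates, we find smooth functions $D_j$ with
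$$|D_j-d_{t_j}(x,\cdot)|\leq C\sqrt{t_j},\qquad|\nabla D_j|\leq C,\qquad|\nabla^2D_j|\leq C/\sqrt{t_j}$$
with respect to $g(s)$, for all $s\in[t_{j+1},t_j]$. Let $I_j(s)=\int e^{-D_j/\sqrt t}u\,dV_{g(s)}$. The term $\Sc u$ cancels against the derivative of the volume form, so $I_j'\leq C(tt_j)^{-1/2}I_j$ on $[t_{j+1},t_j]$. By Lemma \ref{dist}, $D_j\geq D_{j+1}-C\sqrt{t_j}$. Hence
$$I_j(s)\leq\exp(C2^{-j/2})\,I_{j+1}(t_{j+1})\qquad\text{for }s\in[t_{j+1},t_j].$$
Iterating, we obtain for $s\in[t/2,t]$ that
$$I_0(s)\leq C\int e^{-d_0(x,\cdot)/\sqrt t}\,u(\cdot,0)\,dV_{g_0}\leq C\sup_y\int_{\B_{g_0}(y,\sqrt t)}u(\cdot,0).$$
For the last inequality, \eqref{ahlfors} lets us cover $\B_{g_0}(x,i\sqrt t)$ by $Ci^ne^{Ci\sqrt\ep}$ balls of radius $\sqrt t$, and we reduce $\ep$ so that $C\sqrt\ep\leq\frac12$. The parabolic mean value inequality at scale $\sqrt t$, which is available by Step 2, now gives \eqref{linear}.

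\emph{Step 4.} Take $u=\ell$ in \eqref{linear}, as Lemma \ref{subsol} allows. This gives the third estimate of \eqref{existconc}. Since $m(r)\leq2^nm(r')$ for $r\leq r'\leq2r$, we have $m\leq C\ep_0$ on $(0,r_0/2]$. Thus for small $\ep_0$ the two bounds on $\ell$ in \eqref{boot} improve by a factor of two. They therefore persist, and the curvature stays bounded, up to time $\ep_0r_0^2$.
\end{proof}

\section{The Cone Extension Lemma}\label{extension}

Let $L$ be a closed orbifold of dimension $k-1$. We shall use repeatedly that the warped product $d\rho^2+\varphi(\rho)^2h$ has curvature
\begin{equation}\label{warp}
\varphi^2\big(\cR_h-\varphi'^2\,h\wedge h\big)-2\varphi\varphi''\,d\rho^2\wedge h .
\end{equation}
In particular, if $h$ satisfies $\cR\succeq\cI$ then so does $d\rho^2+\sin^2\!\rho\,h$.

We call $h$ \emph{fillable} if for every $\rho_0\in(0,1)$ there is a compact Riemannian orbifold $D$, with $\cR\succeq\frac12\cI$, whose metric near its boundary $\{\rho=\rho_0\}=L$ is $d\rho^2+\sin^2\!\rho\,h$, $\rho\leq\rho_0$. We also require $D$ to be homeomorphic, relative to its boundary, to the closed cone over $L$, and to be a manifold if $L$ is a simply connected manifold.

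\begin{lemma}[\textbf{\emph{Cone Extension Lemma}}]\label{CEL}
Let $k\geq3$, and let $\cH$ be a $C^\infty$-compact set of metrics on $L$ with $\cR\succeq\cI$. There is $\ep=\ep(\cH)>0$ such that if $h,h'\in\cH$ satisfy $\|h'-h\|_{C^2(h)}\leq\ep$ and $h$ is fillable, then $h'$ is fillable.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{CEL}]
For small $r>0$, take a filling $D$ of $h$ with boundary at $\rho=r$. Attach to it $[r,\pi/2]\times L$ with the metric
$$d\rho^2+\sin^2\!\rho\,\big(h+\chi(\rho/r)(h'-h)\big),$$
where $\chi$ is a fixed cut-off function, equal to $0$ near $1$ and to $1$ on $[2,\infty)$. Doubling across $\rho=\pi/2$ gives a closed orbifold $(M,g_r)$.

Although we know almost nothing about $D$, the constants below depend only on $\cH$. Since $D$ has $\Ric\geq0$ and its boundary has principal curvatures $\cot r$, every point of $D$ lies within $\tan r$ of the boundary. Hence $D$ has diameter at most $Cr$. The function $\ell$ vanishes outside the two annuli $r\leq\rho\leq2r$, and on them $\ell\leq C\ep r^{-2}$. Bishop--Gromov at scales below $Cr$, and the warped product structure at larger scales, give \eqref{ahlfors} with $r_0=1$ and $v=v(\cH)$. Furthermore,
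$$m(s)\leq C\ep\min\{(s/r)^2,(r/s)^{k-2}\}.$$
As $k\geq3$, we can fix $\ep=\ep(\cH)$ so that \eqref{dini} holds for all small $r$. Proposition \ref{exist} gives flows $g_r(t)$, with existence time and estimates independent of $r$.

Let $u=(\lambda_{\cC_{\cos}}+1)_+$. Initially $u\leq Cr^{-2}$, and $u$ is supported in a set of volume at most $Cr^k$. By \eqref{linear},
\begin{equation}\label{reset}
\cR_{g_r(t)}\succeq\big(1-Ct^{-k/2}r^{k-2}\big)\cI .
\end{equation}
Now fix $\rho_0\in(0,1)$. For $r\leq\rho_0/10$, Lemma \ref{initial} applied in orbifold charts shows that $\|g_r(t)-g_r\|_{C^2}\leq C(\cH,\rho_0)\,t$ on $\rho_0/2\leq\rho\leq\rho_0$, for small $t$. On this region we interpolate, using a fixed cut-off function, from $g_r(t)$ on the inside to $g_r=d\rho^2+\sin^2\!\rho\,h'$ on the outside. Choose $t$ small and then $r$ small. By \eqref{reset}, the resulting metric on $D\cup([r,\rho_0]\times L)$ has $\cR\succeq\frac12\cI$.
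\end{proof}

\begin{proposition}\label{fill}
Let $(L,h)$ be a closed smooth surface, or a closed orbifold of dimension at least three. If $\cR_h\succeq\cI$, then $h$ is fillable.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{fill}]
By Lemma \ref{subsol}, the Ricci flow from $h$ keeps $\cR\succeq\cI$. After normalisation it converges smoothly to a metric of constant positive curvature, by Theorem \ref{round}. Rescaling along the way, we obtain a compact path of metrics with $\cR\succeq\cI$ from $h$ to a metric of constant curvature one. The latter is $S^{k-1}/\Gamma$ for a finite group $\Gamma\subset O(k)$, and is filled by balls in $S^k/\Gamma$. Finitely many applications of Lemma \ref{CEL} lead back to $h$.
\end{proof}

We now put these fillings in the form that will be needed. Write $C(L)$ for the cone over $L$, with metric $g_C=dr^2+r^2h$.

\begin{definition}\label{capdef}
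Let $\ep,s\in(0,1)$. An \emph{$(\ep,s)$-cap} for $(L,h)$ is a Riemannian orbifold $(F,g_F)$ with a proper continuous map $p:F\to C(L)$, such that $f:=(r\circ p)^2$ is smooth and, with
$$S:=g_F-\tfrac12\nabla^2f,\qquad q:=f-\tfrac14|\nabla f|^2,$$
the following hold.
\begin{enumerate}
\item[(a)] The map $p$ restricts to an isometry $\{f\geq1\}\to\{r\geq1\}$, and this restriction extends to a homeomorphism $F\to C(L)$.
\item[(b)] We have $|q|\leq\ep$. At each point, either $|S|\leq\ep$ and $\cR_F\succeq-\ep\cI$, or else $S\geq0$ and $\cR_F\succeq2S\wedge S$.
\item[(c)] The map $p$ is a diffeomorphism from $\{f>0\}$ to $\{r>0\}$, and there $p^*g_C\leq(1+\ep)g_F$. On $\{f\geq s\}$ also $g_F\leq(1+\ep)p^*g_C$.
\item[(d)] Each point of $\{f<1\}$ is joined to $\{f=1\}$ by a path of length at most $2$ along which $f$ is nondecreasing.
\end{enumerate}
\end{definition}

\begin{lemma}\label{caps}
Let $0<\ep\leq\ep(k)$. Suppose that $(L,h)$ is a circle of length at most $2\pi(1+\ep)$, or that $L$ is as in Proposition \ref{fill} and $\cR_h\succeq(1-\ep)\cI$. Then for every $s\in(0,1)$ it has a $(C(k)\ep,s)$-cap. The cap is a manifold if $L$ is a circle or a simply connected manifold.
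\end{lemma}

\begin{proof}[Proof of Lemma \ref{caps}]
Put $a=1-\ep$ and $\tilde h=a^2h$, and choose $\rho_0$ with $\cos\rho_0>a$. Let $D$ be a filling of $\tilde h$ with boundary at $\rho_0$. If $L$ is a circle, then $\tilde h$ has length less than $2\pi$, and we take for $D$ a rotationally symmetric disc of positive curvature with the same form near its boundary.

Extend the metric by $d\rho^2+\varphi^2\tilde h$ for $\rho\geq\rho_0$. Here $\varphi$ is a concave continuation of $\sin\rho$, with $\varphi''<0$ on $[\rho_0,\rho_0+1]$ and $\varphi'=a$ for large $\rho$. Let $f$ be smooth, zero on $D$, and a function of $\rho$ outside $D$, with $0<f''\leq2$ for $\rho>\rho_0$ and $f''=2$ for $\rho\geq\rho_0+1$.

On $D$ we have $S=g_F$. Outside $D$, the radial and tangential eigenvalues of $S$ are
$$1-\tfrac12f''\qquad\text{and}\qquad1-\frac{f'\varphi'}{2\varphi}.$$
Both lie in $[0,1]$, because $f'\leq2(\rho-\rho_0)$ and $\varphi\geq(\rho-\rho_0)\varphi'$. For $\rho\geq\rho_0+1$ the first vanishes and the second is $O(1/\rho)$. By \eqref{warp}, $\cR_F$ lies in the interior of $\cC_{\cos}$ on $D\cup\{\rho\leq\rho_0+1\}$, and beyond this set $\cR_F\succeq\sin^2\!\rho_0\,\varphi^2\,\tilde h\wedge\tilde h$. Hence $\cR_F\succeq c\,S\wedge S$ everywhere, for some $c>0$.

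Since $q'=f'(1-\frac12f'')$, the function $q$ is nonnegative and bounded. In particular $(\sqrt f)'\leq1$, and so $\varphi\geq a\sqrt f$. Shift $\rho$ so that $\varphi=a\rho$ for large $\rho$.

Now multiply $g_F$ and $f$ by $\vartheta^2$, and $\rho$ by $\vartheta$, where $\vartheta$ is small. The constant $c$ becomes $c\vartheta^{-2}\geq2$, and $q=O(\vartheta^2)$. Outside a set of diameter $O(\vartheta)$ the metric is $d\rho^2+a^4\rho^2h$, and $f\to\rho^2$ smoothly on compact subsets of $\{\rho>0\}$ as $\vartheta\to0$.

Finally, on $\frac12\leq\rho\leq1$ use a fixed cut-off function to change the warping factor from $a^2\rho$ to $\rho$, and to change $f$ to $\rho^2$. For small $\vartheta$, these changes have $C^2$ norm at most $C\ep$. By \eqref{warp}, the first alternative of (b) holds for $\rho\geq\frac12$, with $C(k)\ep$ in place of $\ep$. Let $p$ send $D$ to the tip and $(\rho,\theta)$ to $(\sqrt f,\theta)$. Properties (a), (c) and (d) then hold once $\vartheta$ is small.
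\end{proof}

\section{Smoothing Polyhedral Spaces}\label{euclid}

Let $\delta>0$ be a smooth function on an open subset of an affine space with a constant nondegenerate metric $dz^2$. Let $f$ be a smooth function on $(F,g_F)$, with $S$ and $q$ as in Definition \ref{capdef}. On the product we consider
\begin{equation}\label{tubemetric}
g=dz^2+\delta^2g_F+\delta\,d\delta\,df+f\,d\delta^2 .
\end{equation}
Where $g_F=d\rho^2+\rho^2h$ and $f=\rho^2$, the substitution $r=\delta\rho$ turns this into $dz^2+dr^2+r^2h$. So \eqref{tubemetric} inserts a cap at the variable scale $\delta(z)$. If $\Theta(a,w)=\delta w+\frac12d\delta(a)\nabla f$, where $w$ is tangent to $F$, then
\begin{equation}\label{theta}
g=dz^2+q\,d\delta^2+g_F(\Theta,\Theta).
\end{equation}

\begin{lemma}\label{formula}
Where $W:=1+q|\nabla\delta|^2>0$, the curvature of \eqref{tubemetric} is
$$\cR_g=\delta^2\cR_F+\frac1W\Big(-\delta^2|\nabla\delta|^2\,S\wedge S-2\delta\,\nabla^2\delta\wedge S+q\,\nabla^2\delta\wedge\nabla^2\delta\Big),$$
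all tensors on the right being pulled back from the two factors.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{formula}]
Locally, take an isometric embedding $\iota_0$ of $F$ into a Euclidean space. Add two null coordinates $y_1,y_2$ with metric $2\,dy_1dy_2$, and set $\iota=(\iota_0,1,\frac12(f-|\iota_0|^2))$. Then $\iota$ is isometric and $\langle\iota,\iota\rangle=f$. Its second fundamental form $\mathrm{II}$, and the normal part $\iota^\perp$ of the position vector, satisfy
$$\langle\mathrm{II},\iota^\perp\rangle=-S,\qquad\langle\iota^\perp,\iota^\perp\rangle=q .$$
The map $(z,\xi)\mapsto(z,\delta(z)\iota(\xi))$ induces the metric \eqref{tubemetric}. Its tangent space is spanned by $0\oplus d\iota(TF)$ and the vectors $(a,d\delta(a)\iota^\perp)$. Modulo $0\oplus d\iota(TF)$, its second derivative is $(0,N)$, with $N=\nabla^2\delta\,\iota^\perp+\delta\,\mathrm{II}$. The normal parts of two values $N_1,N_2$ of this form have inner product
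$$\langle N_1,N_2\rangle-W^{-1}|\nabla\delta|^2\langle N_1,\iota^\perp\rangle\langle N_2,\iota^\perp\rangle .$$
With $P=q\nabla^2\delta-\delta S$, the Gauss equation therefore gives
$$\cR_g=\delta^2\cR_F-2\delta\,\nabla^2\delta\wedge S+q\,\nabla^2\delta\wedge\nabla^2\delta-W^{-1}|\nabla\delta|^2P\wedge P ,$$
which expands to the stated formula.
\end{proof}

Suppose now that $dz^2$ is Euclidean, that $\delta$ is \emph{concave} with $|\nabla\delta|\leq1$ and $\delta|\nabla^2\delta|\leq1$, and that $F$ is an $(\ep,s)$-cap with $\ep\leq\frac12$. On $\{f<4\}$, \eqref{theta} gives
\begin{equation}\label{compare}
dz^2+\delta^2g_F\leq Cg .
\end{equation}
Where the second alternative of (b) holds, the first three terms in Lemma \ref{formula} have their sum in $\cC_{\cos}$. All other terms are controlled by \eqref{compare}, and we conclude that
\begin{equation}\label{tubebound}
\cR_g\succeq-C(n)\,\ep\,\delta^{-2}\,\cI .
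\end{equation}
It is essential that this constant does not depend on the cap. We use \eqref{tubebound} to smooth polyhedra whose angles may slightly exceed $2\pi$.

\begin{proposition}\label{smooth}
Given $n$ and $\Lambda$, there exist $\ep_1>0$ and $C<\infty$ with the following property. Let $X$ be a compact $0$-polyhedral space, each $n$-simplex of which is affinely $\Lambda$-bi-Lipschitz to the unit regular simplex. Suppose that its cone angles are at most $2\pi(1+\ep)$, where $0<\ep\leq\ep_1$. Then there are a closed Riemannian orbifold $M$ with $\cR\succeq-C\ep\cI$, and a surjective $(1+C\ep)$-Lipschitz map $\pi:M\to X$, such that
\begin{equation}\label{upper}
d_M(x,y)\leq(1+C\ep)\,d_X(\pi x,\pi y)+C .
\end{equation}
The orbifold $M$ is homeomorphic to $X$, and is a manifold if $X$ is a PL manifold.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{smooth}]
Constants depend only on $n$ and $\Lambda$.

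\emph{Step 1. The tubes.} Let $\sigma$ be a simplex of codimension at least two, with barycentric coordinates $\beta_0,\ldots,\beta_j$. On its interior $\sigma^\circ$, define
$$\delta_\sigma=c\int\min_i(\xi_i\beta_i)\prod_i\chi(\xi_i)\,d\xi,$$
where $\chi$ is a smooth probability density supported in $[1,2]$, and $c=c(n,\Lambda)$ is small. This function is smooth and concave, and lies between $c\min\beta_i$ and $2c\min\beta_i$. It satisfies $|\nabla^l\delta_\sigma|\leq C_l\delta_\sigma^{1-l}$, with $C_1,C_2\leq1$. As a function of the $\beta_i$, it is homogeneous of degree one, and is locally independent of those that exceed twice the smallest.

Near $\sigma^\circ$, the space $X$ is the product of $\sigma^\circ$ with a cone. Let $z_\sigma$ be the projection to $\sigma^\circ$, let $r_\sigma$ be the radial function of the cone, and put
$$T_\sigma=\{r_\sigma<2\delta_\sigma(z_\sigma)\},\qquad T'_\sigma=\{r_\sigma<\delta_\sigma(z_\sigma)\}.$$
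For small $c$, the barycentric coordinates of a point of $T_\sigma$ differ from those of its projection $z$ by at most $\frac14\min\beta_i(z)$. So $T_\sigma$ embeds in the open star of $\sigma$. On it, each coordinate belonging to a vertex of $\sigma$ is at least three times each of the remaining coordinates. This has two consequences.
\begin{enumerate}
\item[(T1)] Two tubes meet only if one of the simplices is a face of the other.
\item[(T2)] Let $\tau$ be a proper face of $\sigma$, with affine hull $A_\tau$. On $T_\sigma\cap T_\tau$, the function $\delta_\sigma(z_\sigma)$ is homogeneous of degree one about every point of $A_\tau$.
\end{enumerate}
For (T2), note that $z_\sigma$ then lies in $T_\tau$, where $\delta_\sigma$ depends only on coordinates that vanish on $A_\tau$.

Let $b_k(x)$ be the $(n-k+1)$-th largest barycentric coordinate of $x\in X$. It vanishes exactly on $X^{(n-k-1)}$, and $b_n\geq1/(n+1)$. We also have the following.
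\begin{enumerate}
\item[(T3)] If $\sigma$ has codimension $k$, then $b_k$ is comparable to $\delta_\sigma$ on $T_\sigma$. Outside the union of the $T'_\sigma$ of codimension $k$, we have $b_k\leq Cb_{k-1}$.
\end{enumerate}
For the second statement, suppose that $b_{k-1}/b_k$ is small at $x$. Let $\sigma$ be spanned by the $n-k+1$ vertices with the largest coordinates. Then $r_\sigma\leq Cb_{k-1}$ and $\delta_\sigma\geq cb_k/2$, so $x\in T'_\sigma$.

\emph{Step 2. The induction.} For $k=1,\ldots,n$ we construct a Riemannian orbifold $(Y_k,g_k)$ and a proper surjection $\pi_k:Y_k\to X\setminus X^{(n-k-1)}$ with connected fibres. We pull back functions and tubes by $\pi_k$ without changing their names. We require the following.
\begin{enumerate}
\item[(H1)] $\cR_{g_k}\succeq-C\ep\,b_k^{-2}\,\cI$.
\item[(H2)] For $\tau$ of codimension greater than $k$ and $a\in A_\tau$, the function $u_a=|z_\tau-a|^2+r_\tau^2$ is smooth on $T_\tau$, and satisfies $\nabla^2u_a=2g_k$ and $|\nabla u_a|^2=4u_a$.
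\end{enumerate}
We start with the flat manifold $Y_1=X\setminus X^{(n-2)}$.

Suppose that $Y_{k-1}$ has been constructed, and let $\sigma$ have codimension $k$. We drop the subscript $\sigma$. Expanding (H2) in powers of $a$ shows that on $T$ the components of $z$ have parallel orthonormal gradients, that $\nabla r$ is a unit vector orthogonal to them, and that $\frac12\nabla^2r^2=g_{k-1}-dz^2$. The map $(z,r)$ is a proper submersion onto the convex set $\{0<r<2\delta(z)\}$. Integrating the gradients, we find that
$$g_{k-1}=dz^2+dr^2+r^2h$$
on $T$, for a closed connected orbifold $(L,h)$ of dimension $k-1$.

If $k=2$, then $L$ is a circle of length at most $2\pi(1+\ep)$. If $k\geq3$, then (H1) and (T3), evaluated at $r=\delta$, give $\cR_h\succeq(1-C\ep)\cI$. If $k=3$, then $L$ is a smooth surface, because the caps of circles are manifolds. So in every case Lemma \ref{caps} provides a $(C\ep,s)$-cap $F$, with $s$ to be fixed in Step 3.

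Replace $T$ by $\sigma^\circ\times\{f<4\}$, with the metric \eqref{tubemetric}. We map this to $\sigma^\circ\times C(L)$ by $(z,\xi)\mapsto(z,\delta(z)\cdot p(\xi))$, so that $r^2=\delta^2f$. The map is an isometry where $f\geq1$. By (T1) we can make the replacement for all $\sigma$ of codimension $k$ at once. This defines $Y_k$, and composing with $\pi_{k-1}$ (extended by the identity of $\sigma^\circ$) defines $\pi_k$.

Property (H1) follows from \eqref{tubebound} inside the sets $T'_\sigma$, and from the previous stage outside them, using (T3) in both cases.

We need to check (H2) only on $T_\sigma\cap T_\tau$, where $\tau$ is a proper face of $\sigma$. There $u_a=|z-a|^2+\delta^2f$. By (T2), the vector field $V=(z-a)\cdot\partial_z$ on $\sigma^\circ\times F$ satisfies $V\delta=\delta$. From \eqref{tubemetric} we then read off
$$\mathcal L_Vg_k=2g_k,\qquad g_k(V,\cdot)=\tfrac12du_a,\qquad g_k(V,V)=u_a ,$$
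which is (H2).

Set $M=Y_n$ and $\pi=\pi_n$. By (a), each stage replaces $\sigma^\circ\times C(L)$ by a homeomorphic copy, and the homeomorphism commutes with the dilations about the faces of $\sigma$. So neither $X$ nor any link changes its homeomorphism type. If $X$ is a PL manifold, it follows inductively that each $L$ is a manifold homeomorphic to a sphere, and that each cap is a manifold.

\emph{Step 3. Distances.} Where $f>0$, the metric $g_k$ differs from the pull-back of $g_{k-1}$ by $\delta^2(g_F-p^*g_C)$. Where $f=0$, we have $g_k\geq dz^2$. By (c) and \eqref{compare}, $\pi$ is $(1+C\ep)$-Lipschitz. If $s$ is small, it is also a local $(1+C\ep)$-bi-Lipschitz diffeomorphism over any prescribed compact subset of $X\setminus X^{(n-2)}$.

Let $G$ be the complement in $X$ of all the $T'_\sigma$. Since the links are connected, paths can be pushed off $X^{(n-2)}$ with an arbitrarily small increase in length. As $G$ is compact, there is a compact subset of $X\setminus X^{(n-2)}$ in which any two points of $G$ are joined by a path exceeding their distance by at most $1$. We fix $s$ accordingly, and obtain \eqref{upper} for points lying over $G$.

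Finally, any point of $M$ can be moved to $\pi^{-1}(G)$ as follows. For $k=n,n-1,\ldots,2$ in turn, if the point lies in some $T'_\sigma$ of codimension $k$, keep $z_\sigma$ fixed and follow the path in (d) to $r_\sigma=\delta_\sigma$. For each face $\tau$ of $\sigma$, this keeps $z_\tau$ fixed and does not decrease $r_\tau$. The path therefore avoids the regions changed at later stages, and has length at most $2\delta_\sigma$. This proves \eqref{upper}.
\end{proof}

\noindent
The same construction gives the local smoothing theorem.

\begin{proof}[Proof of Theorem \ref{local}]
Suppose first that $\kappa=0$. Let the constant $c=c_\sigma$ in Step 1 depend on $\sigma$, and take it so small that also $T_\sigma\subset U$ and $\delta_\sigma\leq\ep$. The constants of the construction now depend on the nearby simplices, but still not on the caps.

Use an $(\ep_\sigma,s_\sigma)$-cap along $\sigma$. In codimension two, any $\ep_\sigma>0$ is available, because the cone angles are at most $2\pi$. In higher codimension, (T1) shows that the link of $\sigma$ is affected only by the caps along the finitely many simplices $\sigma'\supsetneq\sigma$. It therefore satisfies $\cR\succeq(1-C_\sigma\sum\ep_{\sigma'})\cI$. So we may prescribe the $\ep_\sigma$ first for vertices, then for edges, and so on, each as small as we please. By local finiteness we can achieve $\cR\succeq-\ep\cI$, with $\pi$ proper and $(1+\ep)$-Lipschitz.

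If $X$ is complete, it follows that $M$ is complete. On any given bounded set, Step 3 yields \eqref{upper} with an additive error $O(\ep)$ in place of $C$, once the $s_\sigma$ are small. This gives the convergence.

If $\kappa\neq0$, scale so that $\kappa=\pm1$. Each simplex is then the intersection of a simplicial cone, in Euclidean or Minkowski space, with the quadric $\{u_0=\kappa\}$, where $u_0(x)=\langle x,x\rangle$. We apply the construction to the union of these cones, with the apex removed. Linear coordinates on the cones replace barycentric coordinates, and $A_\sigma$ is the linear span of $\sigma$. The normal cones are Euclidean and have the same cone angles as before.

Each $\delta_\sigma$ is concave, and is now also homogeneous about the origin. So the verification of (H2) shows that $\nabla^2u_0=2g_k$ and $|\nabla u_0|^2=4u_0$ hold everywhere, at every stage. By the Gauss equation, the curvature of $g_k$ restricts on the hypersurface $\{u_0=\kappa\}$ to $\cR-\kappa\cI$, where $\cR$ is the curvature of that hypersurface.

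Lemma \ref{formula} holds in either signature, and $\cC_{\cos}$ does not depend on a metric. For small $c_\sigma$ we have $-1\leq|\nabla\delta_\sigma|^2\leq1$. All the estimates therefore carry over to $\{u_0=\kappa\}$, provided that \eqref{compare} holds there with an auxiliary Euclidean norm $\|dz\|^2$ on its left-hand side. To see that it does when $\kappa=-1$, note that on this hypersurface $z$ ranges over a compact set of timelike vectors, and that $du_0=0$ reads
$$\langle z,dz\rangle=-\delta\big(\tfrac12df(\Theta)+q\,d\delta\big).$$
So $dz$ lies within $C\delta(|\Theta|+\|dz\|)$ of the spacelike hyperplane $z^\perp$. For small $c_\sigma$ and $\ep_\sigma$, \eqref{theta} now gives $g\geq C^{-1}\|dz\|^2+\frac12|\Theta|^2$, as required. The hypersurface $\{u_0=\kappa\}$ at the last stage is the desired orbifold.
\end{proof}

\section{Curved Simplices}\label{curved}

If the simplices are curved, the normal cones change along the strata. Rather than construct families of caps, we replace $X$ near $Z:=X^{(n-2)}$ by a Euclidean polyhedron of small mesh $\eta$. This costs a curvature error of size $1/\eta$ on a set of volume $\eta^2$, which is small enough for \eqref{linear}.

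\begin{proof}[Proof of Theorem \ref{main}]
Let $g$ be the metric of $X$. Constants may depend on $(X,g)$, but not on $\eta$.

\emph{Step 1. Smoothing near $Z$.} Order the vertices of $X$, and take the edgewise subdivision \cite{EG} in which each edge is cut into $1/\eta$ parts. Up to translation and scaling by $\eta$, the small simplices have finitely many shapes in the original barycentric coordinates. Give each small simplex the Euclidean metric with the same edge lengths as $g$. This differs from $g$ by a factor $1+O(\eta)$.

Call a small simplex \emph{essential} if it lies in $Z$, and \emph{inessential} otherwise. At an interior point of an inessential simplex, the tangent cone of $(X,g)$ is $\R^n$. Hence the Euclidean cone angles are at most $2\pi+C\eta$, and the link of an inessential simplex is $(1+C\eta)$-bi-Lipschitz to a unit sphere.

Scale lengths by $1/\eta$, and carry out the construction of Proposition \ref{smooth} with $\ep=C\eta$. Along inessential simplices we make a special choice of caps. It will ensure that, outside the essential tubes treated so far, $\pi_k$ is a local $(1+C\eta)$-bi-Lipschitz homeomorphism from a manifold, and
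\begin{equation}\label{tame}
|\nabla^j\cR_{g_k}|\leq C_j\,\eta\,b_k^{-2-j}\qquad\text{for all }j\geq0 .
\end{equation}

Suppose that this holds at stage $k-1$, and let $\sigma$ be inessential of codimension $k$. Every simplex containing $\sigma$ is inessential, so by (T1) these properties hold throughout $T_\sigma$. Thus the link $(L,h)$ is $(1+C\eta)$-bi-Lipschitz to a unit sphere, and satisfies $|\nabla^j(\cR_h-\cI)|\leq C_j\eta$. By Lemma \ref{almost}, or directly if $k=2$, there is a unit round metric $h_0$ on $L$ with $\|h-h_0\|_{C^j}\leq C_j\eta$. Take $F=\R^k$ with
$$g_F=d\rho^2+\rho^2\big(h_0+\chi(\rho)(h-h_0)\big),\qquad f=\rho^2,$$
where $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Let $p$ be the identity in polar coordinates. Then $q=0$, while $S$ and $\cR_F$ are $O(\eta)$ together with all their derivatives. So $F$ is a $(C\eta,s)$-cap for every $s$. At the scale $\delta_\sigma$, the metric \eqref{tubemetric} has uniformly bounded geometry. Lemma \ref{formula} and (T3) therefore give \eqref{tame} at stage $k$.

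Undoing the scaling, we obtain $\pi:M'\to X$, where $M'$ has $\cR\succeq-C\eta^{-1}\cI$. Over the complement of a $C\eta$-neighbourhood of $Z$, the map $\pi$ is a local $(1+C\eta)$-bi-Lipschitz homeomorphism, and
\begin{equation}\label{flatzone}
|\nabla^j\cR|\leq C_j\eta^{-1-j}\qquad\text{for all }j\geq0 .
\end{equation}

\emph{Step 2. Smoothing away from $Z$.} Here we argue as in \cite{Miao}. If $A$ is large, then outside the $A\eta$-neighbourhood of $Z$ the original $(n-1)$-simplices have disjoint Fermi collars $\{|y|<2\eta\}$. These define a smooth structure, in which
$$g=dy^2+\gamma_y-|y|B,$$
where $\gamma_y$ is $C^1$ and piecewise smooth in $y$. Replace $|y|$ by $\eta\,w(y/\eta)$, where $w$ is smooth and convex and $w(y)=|y|$ for $|y|\geq1$. Mollify $\gamma_y$ in $y$ at scale $\eta$, within $\{|y|<\eta\}$, keeping its $C^2$ norm bounded.

The new metric is within $O(\eta)$ of $g$, and satisfies \eqref{flatzone}. In the collars,
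\begin{equation}\label{collar}
\cR=\eta^{-1}w''(y/\eta)\,B\wedge dy^2+O(1).
\end{equation}

\emph{Step 3. Gluing.} Increase $A$ if necessary, and consider the zone $A\eta<d_X(\cdot,Z)<2A\eta$. After scaling by $1/\eta$, the two smoothings satisfy the hypotheses of Lemma \ref{almost} there, with $K=0$. We use the resulting map $\Phi$ to glue the part of $M'$ near $Z$ to the outer manifold of Step 2, and we interpolate the metrics with a cut-off function at scale $\eta$. The curvature in the zone remains $O(\eta^{-1})$. We obtain a closed orbifold $M_\eta$, which is a manifold if $X$ is a PL manifold.

Define $P:M_\eta\to X$ to be $\pi$ on the inner piece and the inclusion on the rest. On the overlap the two prescriptions differ by $O(\eta^2)$. Cutting paths into pieces of length $\eta$, and arguing as for \eqref{upper}, we get
$$|d_{M_\eta}(x,y)-d_X(Px,Py)|\leq C\eta .$$
The image of $P$ is $C\eta$-dense.

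Each ball of radius $C\eta$ in $M_\eta$ contains an almost isometric copy of a ball of radius $\eta/C$ about the centre of a small $n$-simplex. Also $\Ric\geq-C/\eta$. So Bishop--Gromov gives \eqref{ahlfors} at scales up to $C\eta$. Comparing $C\eta$-nets in $M_\eta$ and in $X$ gives it at all larger scales up to a fixed $r_0$, with $v$ independent of $\eta$.

Let $N_i\subset M_\eta$ be the preimage of the $C\eta$-neighbourhood of $X^{(n-i)}$, for $i=1,2$. The same comparison of nets shows that
$$\Vol(N_i\cap\B(x,r))\leq C\eta^ir^{n-i}\qquad\text{for }r\geq\eta.$$
We have $\ell\leq C/\eta$ on $N_1$, and $\ell\leq C$ elsewhere. Hence $m(r)\leq Cr$ for all $r\leq r_0$. After reducing $r_0$, independently of $\eta$, condition \eqref{dini} holds.

\emph{Step 4. The flow.} Proposition \ref{exist} gives flows on $M_\eta$ over a fixed interval $[0,T]$, satisfying \eqref{mainest} and a uniform lower volume bound. As $\eta\to0$, a subsequence converges smoothly to a flow $g(t)$, $t\in(0,T]$, on a closed orbifold $M$. If the $M_\eta$ are manifolds, then so is $M$. By Lemma \ref{dist},
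$$d_{g(s)}-C\sqrt t\leq d_{g(t)}\leq e^{C\sqrt t}d_{g(s)}\qquad\text{for }0<s\leq t,$$
and on $M_\eta$ the same holds down to $s=0$. So $d_{g(t)}$ converges uniformly, as $t\downarrow0$, to a metric $d_0$ that induces the topology of $M$, and $(M,d_0)$ is at Gromov--Hausdorff distance zero from $X$. We identify the two by an isometry.

It remains to prove the lower bounds. On $M_\eta$, let $u=(\kappa-\Sc)_+$ in case 1), and $u=(\lambda_\cC+\kappa)_+$ in case 2). At time zero, $u\leq C/\eta$ on $N_2$ and $u=0$ outside $N_1$. By \eqref{collar} and the hypothesis on $B$, we also have $u\leq C$ on $N_1\setminus N_2$. Thus
$$\int_{M_\eta}u(\cdot,0)\leq C\eta .$$
In case 1), and in case 2) with $\kappa\geq0$, Lemma \ref{subsol} and \eqref{linear} give $u(\cdot,t)\leq C\eta\,t^{-n/2}$. So $u$ vanishes in the limit. In case 2) with $\kappa<0$, we apply \eqref{linear} to $(\lambda_\cC)_+\leq|\kappa|+u$ instead, and obtain $\lambda_\cC\leq C|\kappa|$ in the limit.
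\end{proof}

\appendix
\section{Appendix -- Auxiliary Results}

Short-time existence, the maximum principle, Shi's estimates, the Bishop--Gromov and Toponogov theorems, the soul theorem, and compactness for flows with bounded curvature and a lower volume bound all hold for orbifolds; see \cite{KL}. So do the following distance estimates, of which the first is due to Hamilton and Perelman \cite[Lemma 8.3]{Per} and the second is immediate.

\begin{lemma}\label{dist}
If a Ricci flow on a closed orbifold satisfies $|\Rm|\leq A/t$, then for $s\leq t$,
$$d_{g(s)}-C(n)\sqrt{At}\leq d_{g(t)}\leq\exp\Big((n-1)\int_s^t\sup\ell\Big)d_{g(s)} .$$
\end{lemma}

\begin{lemma}\label{ancient}
A complete ancient Ricci flow on an orbifold, with bounded nonnegative curvature operator and Euclidean volume growth, is flat.
\end{lemma}

\begin{proof}
For manifolds this is \cite[Proposition 11.4]{Per}. In general, consider a soul of one time slice. Busemann functions are convex and bounded along its complete geodesics, hence constant along them. So every ray issuing from the soul is normal to it. If the soul had positive dimension, the directions of rays at one of its points would have measure zero, and the volume growth could not be Euclidean. The soul is therefore a point, and the orbifold is diffeomorphic to $\R^n/\Gamma$ with $\Gamma$ finite. Now lift the flow to $\R^n$.
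\end{proof}

\begin{theorem}[{Hamilton \cite{Ham}; B\"ohm--Wilking \cite[Theorem 1 and \S5]{BW}}]\label{round}
On a closed surface, or on a closed orbifold of dimension at least three, the normalised Ricci flow of a metric with positive curvature operator converges smoothly to a metric of constant positive curvature.
\end{theorem}

\noindent
The next statement combines the local estimate of B.-L. Chen and Simon (see \cite[Theorem 3.1]{Chen} and \cite[\S8]{ST}) with Shi's estimates in the presence of initial derivative bounds.

\begin{lemma}\label{initial}
Suppose that a Ricci flow on an $n$-manifold satisfies $|\Rm|\leq A/t$ on a relatively compact ball $\B_{g(0)}(x,r)$, and that $|\nabla^j\Rm|\leq A$ there at time zero for $j\leq2$. Then these derivatives are bounded by $C(n,A,r)$ on $\B_{g(0)}(x,r/2)$, for as long as the flow exists and $t\leq T(n,A,r)$.
\end{lemma}

\noindent
Finally, we record a linear form of the usual centre of mass construction \cite{Kar}.

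\begin{lemma}\label{almost}
Let $K\in\{0,1\}$. Let $\pi:(M,g)\to(M',g')$ be a locally $(1+\eta)$-bi-Lipschitz homeomorphism of Riemannian $n$-manifolds, both satisfying $|\nabla^j(\cR-K\cI)|\leq A_j\eta$ for all $j\geq0$. Suppose that relatively compact unit balls in $M$ have volume at least $v>0$. If $\eta$ is small, then on $\{x:\B_g(x,2)\subset\subset M\}$ there is a smooth embedding $\Phi$ into $M'$ with
$$d(\Phi,\pi)\leq C_0\eta,\qquad|\nabla^j(\Phi^*g'-g)|\leq C_j\eta .$$
The constants and the required smallness depend only on $n$, $v$ and the $A_j$.
\end{lemma}

\begin{proof}
The curvature and volume bounds give a lower bound on the injectivity radii. Take normal coordinates on balls of a fixed small radius about $x$ and $\pi(x)$. By the Jacobi equation, both metrics differ from the model of curvature $K$ by $O(\eta)$ in every $C^j$. Comparing distances to $n+1$ points in general position shows that $\pi$ is within $O(\eta)$ of an isometry $\Phi_x$ of the model.

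Each $\Phi_x$, regarded as a map into $M'$, satisfies the required estimates. Two of them differ by $O(\eta)$ in $C^0$ on their overlap. They then differ by $O(\eta)$ in every $C^j$, because the covariant Hessian of a map is controlled by the derivative of the pulled-back metric. Choose the points $x$ in a net, and let $\Phi$ be the centre of mass of the $\Phi_x$ with respect to a partition of unity with bounded derivatives. Locally $\Phi$ differs from each $\Phi_x$ by $O(\eta)$ in every $C^j$. So it satisfies the estimates and is injective on balls of a fixed radius. As it is close to $\pi$, it is injective.
\end{proof}

\footnotesize
\begin{thebibliography}{99}
\bibitem{BCR} R. Bamler and E. Cabezas-Rivas, recent work on Petrunin's smoothing conjecture (not consulted).
\bibitem{BCRW} R. Bamler, E. Cabezas-Rivas and B. Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}. Invent. Math. 217 (2019).
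\bibitem{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}. Ann. of Math. 167 (2008).
\bibitem{BGP} Yu. Burago, M. Gromov and G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}. Russian Math. Surveys 47 (1992).
\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}. J. Differential Geom. 82 (2009).
\bibitem{Der} A. Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}. Geom. Funct. Anal. 26 (2016).
\bibitem{EG} H. Edelsbrunner and D. Grayson, \emph{Edgewise subdivision of a simplex}. Discrete Comput. Geom. 24 (2000).
\bibitem{GS} P. Gianniotis and F. Schulze, \emph{Ricci flow from spaces with isolated conical singularities}. Geom. Topol. 22 (2018).
\bibitem{Ham} R. Hamilton, \emph{The Ricci flow on surfaces}. Contemp. Math. 71 (1988).
\bibitem{Kar} H. Karcher, \emph{Riemannian center of mass and mollifier smoothing}. Comm. Pure Appl. Math. 30 (1977).
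\bibitem{Ker} M. Kervaire, \emph{A manifold which does not admit any differentiable structure}. Comment. Math. Helv. 34 (1960).
\bibitem{KL} B. Kleiner and J. Lott, \emph{Geometrization of three-dimensional orbifolds via Ricci flow}. Ast\'erisque 365 (2014).
\bibitem{Lav} L. Lavoyer, \emph{Ricci flow from spaces with edge type conical singularities}. Preprint (2023).
\bibitem{LMPS} N. Lebedeva, V. Matveev, A. Petrunin and V. Shevchishin, \emph{Smoothing 3-dimensional polyhedral spaces}. Electron. Res. Announc. Math. Sci. 22 (2015).
\bibitem{Lee} M.-C. Lee, \emph{Ricci flow under Kato-type curvature lower bound}. J. Geom. Anal. 34 (2024).
\bibitem{LM} C. Li and C. Mantoulidis, \emph{Positive scalar curvature with skeleton singularities}. Math. Ann. 374 (2019).
\bibitem{MT} A. D. McLeod and P. M. Topping, \emph{Pyramid Ricci flow in higher dimensions}. arXiv preprint (June 2019).
\bibitem{Miao} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}. Adv. Theor. Math. Phys. 6 (2002).
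\bibitem{Ont} P. Ontaneda, \emph{Riemannian hyperbolization}. Publ. Math. IH\'ES 131 (2020).
\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}. arXiv:math/0211159.
\bibitem{Pet03} A. Petrunin, \emph{Polyhedral approximations of Riemannian manifolds}. Turkish J. Math. 27 (2003).
\bibitem{Sch} A. Schlichting, \emph{Gluing Riemannian manifolds with curvature operators at least $\kappa$}. arXiv:1210.2957.
\bibitem{ST} M. Simon and P. M. Topping, \emph{Local control on the geometry in 3D Ricci flow}. J. Differential Geom. 122 (2022).
\bibitem{Tho} J. Thorpe, \emph{On the curvature tensor of a positively curved 4-manifold}. Proc. 13th Biennial Seminar of the Canadian Math. Congress, Vol. 2 (1972).
\end{thebibliography}

\end{document}
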